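\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\Fqbar}{\overline{\mathbf{F}}_q}
\newcommand{\Vbar}{\overline{V}_{k,a}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Lubin--Tate crystalline representations in large weight]
{The reduction of two-dimensional Lubin--Tate crystalline
representations in arbitrarily large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

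\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\Qp$ with residue field
$\mathbf{F}_q$ and ramification index less than $p/2$. We determine the
reduction modulo $p$ of the irreducible two-dimensional crystalline
representations of $G_F$ with Hodge--Tate weights $0$ and $k-1$ at one
embedding and $0$ at the others. The result holds for every
$k\geq q+2$, and for every slope outside an explicit set of fewer than
$1+2k/(q^2-1)$ elements of $\frac12\ZZ$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $F$ be a finite extension of $\Qp$, with uniformizer $\pi$ and
residue field of cardinality $q=p^f$. The valuation $v$ is normalized
by $v(\pi)=1$, and we put $e=v(p)$ and $v_p=v/e$. Let $L$ be a finite
extension of $F$, enlarged whenever necessary. For $k\geq2$ and
$a\in\MM_L$, put $h=k-1$ and let $D_{k,a}=Le_1\oplus Le_2$ be the
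filtered $\phi_q$-module given by
\[
\begin{cases}\phi(e_1)=\pi^he_2\\ \phi(e_2)=-e_1+ae_2\end{cases}
\quad\text{and}\quad
\mathrm{Fil}^iD_{k,a}=\begin{cases}D_{k,a}&\text{if }i\leq0,\\
Le_1&\text{if }1\leq i\leq h,\\ 0&\text{if }i>h.\end{cases}
\]
Fontaine's contravariant functor attaches to it a crystalline
representation $V_{k,a}$ of $G_F$ (see \cite{CF,KR}). Up to twist,
these are all the absolutely irreducible two-dimensional crystalline
representations whose Hodge--Tate weights vanish away from the given
embedding $F\subset L$. We want to compute the semisimplified reduction
$\Vbar$.

For $F=\Qp$ and $\pi=p$, Berger and Breuil \cite{BB} completed this
computation for $p+2\leq k\leq2p-1$. In unbounded weight, the answer is
known for large slopes $v(a)$ \cite{BLZ,BL}, for slopes in $(0,2)$ when
$p\geq5$ (see \cite{BG,BGR} and the references in \cite{BGV}), in most
cases for slope $2$ \cite{GM}, and in many cases for fractional slopes
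less than $p-1$ \cite{BGV}. For $p\geq11$, the local ghost theorem
\cite{LTXZ} gives the slopes at which a sufficiently generic reducible
reduction occurs; see \cite{Wang} for an extension beyond the generic
case. Apart from the case of large slopes, these results depend on the
representation theory of $\mathrm{GL}_2(\Qp)$. For $F\neq\Qp$, the
computations in large weight that we know of assume that $F$ is
unramified and that the parameters have large valuation \cite{Dou,Guz}.

We give a formula over $F$ with no upper bound on the weight or on the
slope, and with no genericity condition. It is expressed by a finite
sequence of numbers. For an integer $j\geq0$, put $d_j=\fl{j/q}$ and
$m_j=(j+d_j-h)/2$. Call $j$ \emph{flat} if $m_j\in\ZZ$ and \emph{steep}
otherwise. Put
\[
S(j,m)=d_j-m+v\Bigl(\frac{d_j!\,j!}{m!\,(m+h)!}\Bigr),\qquad
s_j^+=S(j,\fl{m_j}),\qquad s_j^-=S(j,\lceil m_j\rceil),
\]
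where $S(j,m)=+\infty$ if $m<0$. Let $j_0=\fl{qh/(q+1)}$ and
$j_1=\lceil qh/(q-1)\rceil-1$, and consider the sequence
\[
+\infty=s^-_{j_0-1},\ s_{j_0}^+,\ s_{j_0}^-,\ s_{j_0+1}^+,\
s_{j_0+1}^-,\ \dots,\ s_{j_1}^+,\ s_{j_1}^-=0 .
\]
We \emph{level} it in steps $i=1,2,\dots$. Step $i$ consists of the
following operation, performed simultaneously for all $J$ with
$j_0<J\leq j_1$ and $v_p(J)=i$.
\begin{itemize}
\item[(a)] If $q\nmid J$, take the least $t\geq1$ with
$s^+_{J-t}>s^-_{J+t-1}$. Of these two terms, let $\Theta$ be the one
whose index is flat. The indices strictly between $J-t$ and $J+t-1$ are
called \emph{discarded}.
\item[(b)] If $q\mid J$ and $s^-_{J-1}\geq s_J^+$, do nothing. If
$q\mid J$ and $s^-_{J-1}<s_J^+$, take the least $t\geq1$ with
$s^+_{J-t}\geq s^-_{J+t-1}$. Let $\Theta$ be the median of these two
terms and of $(s^+_{J-t+1}+s^-_{J+t-2})/2$. This $\Theta$ is called an
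\emph{exceptional slope}.
\end{itemize}
All the terms placed strictly between $s^+_{J-t}$ and $s^-_{J+t-1}$ in
the sequence are then replaced by $\Theta$.

Let $\omega$ be the reduction of the Lubin--Tate character of $\pi$,
and $\mu_\lambda$ the unramified character with value $\lambda$ on a
geometric Frobenius. Let $\ind(\omega_2^r)$ be the representation with
determinant $\omega^r$ whose restriction to inertia is
$\omega_2^r\oplus\omega_2^{qr}$, where $\omega_2$ is the fundamental
character of order $q^2-1$. Finally, put
\[
\lambda(d,n)=\frac{a}{\pi^n}\binom{d+h-n}{n}\Big/\binom dn ,
\]
with the convention that $1/\lambda(n-1,n)=0$.

\begin{maintheorem}
Suppose that $2e<p$ and $k\geq q+2$. The levelled sequence
$(s_j^\pm)$ is well defined and non-increasing, and its finite terms
lie in $\frac12\ZZ$, as do the exceptional slopes. Let
$j_0\leq j\leq j_1$, and write $d=d_j$ and $n=d_j-m_j$.
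\begin{enumerate}
\item If $j$ is steep and $s_j^-<v(a)<s_j^+$, then $\Vbar$ is
irreducible, and
\[ \Vbar=\ind\bigl(\omega_2^{\,h-(q-1)\lceil m_j\rceil}\bigr). \]
\item If $j$ is flat and not discarded, $j\not\equiv0,-1\bmod q$, and
$v(a)=s_j^+$ is not exceptional, then $\lambda(d,n)$ is a unit, and
\[ \Vbar=\omega^{h-n}\mu_\lambda\oplus\omega^n\mu_{\lambda^{-1}}
\quad\text{with}\quad\lambda=\overline{\lambda(d,n)}. \]
\item If $j$ is flat, $q\mid j$, and $v(a)\in[s_j^+,s_{j-1}^-]$ is not
exceptional, then
\[ \Vbar=\omega^n\mu_\lambda\oplus\omega^n\mu_{\lambda^{-1}}
\quad\text{with}\quad
\lambda+\lambda^{-1}=\overline{\lambda(d,n)+1/\lambda(d-1,n)}. \]
\end{enumerate}
Every $a\in\MM_L$ whose valuation is not exceptional falls under one of
these cases, $a=0$ being counted with the elements of very large
valuation.
\end{maintheorem}

There is at most one exceptional slope for each integer strictly
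between $h/(q+1)$ and $h/(q-1)$. In particular there is none if
$q+2\leq k\leq2q-1$, and for $F=\Qp$ with $p$ odd this range is the
theorem of \cite{BB}. Rule (a) only occurs when $f\geq2$, and it
changes the answer already in that range: if $p\mid k-1$, then the
reducible case at slope $1$ disappears and
$\Vbar=\ind(\omega_2^{k-1})$ for every $a$.

We do not treat the exceptional slopes. There the inertial type can
depend on more than $v(a)$. For example, if $F=\Qp$ and $k=2p+1$, the
only exceptional slope is $1/2$, and the answer at that slope depends
on $v(a^2+p)$ \cite[th\'eor\`eme 3.2.1]{Ber10}.

The theorem is obtained by combining Proposition \ref{levelling} with
Corollaries \ref{final1} and \ref{final2}. We expand a period of
$V_{k,a}$ as a Hahn series, whose coefficients satisfy an explicit
linear system. A maximum principle, applied with a suitable weight
function, finds a non-zero coefficient, and the exponent of this
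coefficient gives the action of inertia. This is done in \S2, for all
$F$ and $p$. In \S3 we show that the weight functions exist when
$2e<p$.

Lifting Hahn series to characteristic zero is a known device, see
\cite{Poo,Efi}. The pattern of lines in \S\ref{walls} is the one which
appears in Han's theorem on syzygy gaps \cite{Mon}, and the intervals
levelled by rule (b) are analogous to the near-Steinberg ranges of
\cite{LTXZ}.

\section{Background and notation}

\subsection{Crystalline periods}

Let $C$ be the completion of $\overline F$. Choose
$\pi^\flat\in C^\flat$ given by a system of $p$-power roots of $\pi$,
and put $u=[\pi^\flat]$. Let $\mathbf B^+$ be the completion of
$W_{\OO_F}(\OO_{C^\flat})[1/\pi]$ for the valuations
$v_r(\sum\pi^i[x_i])=\inf(i+rv(x_i))$, $r>0$, and let $\phi$ be its
$q$-Frobenius. The de Rham filtration of $\mathbf B^+$ is given by the
powers of $u-\pi$, and the periods of an admissible filtered module
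with non-negative jumps lie in $\mathbf B^+$ (see \cite{Ber02,FF}).
Since $D_{k,a}$ is admissible (\cite{CF}, \cite[\S3.3]{KR}), evaluation
at $e_1$ gives
\[
V_{k,a}=\{x\in(u-\pi)^h\mathbf B^+\otimes_FL\ :\
\phi^2(x)-a\phi(x)+\pi^hx=0\}.
\]
This space has dimension $2$, and $\det\Vbar=\omega^h$.

\subsection{Expansion in Hahn series}

The field $\mathbf H=\Fqbar(\!(u^{\QQ})\!)$ of series with well-ordered
support is complete and algebraically closed. We fix an
$\Fqbar$-linear embedding $C^\flat\subset\mathbf H$ sending
$\pi^\flat$ to $u$. The group
$\Gamma=\mathrm{Hom}(\QQ/\ZZ[1/p],\Fqbar^\times)$ acts on $\mathbf H$
by $u^s\mapsto\gamma(s)u^s$. Let $g_0$ be the automorphism which raises
the coefficients to the power $q$.

These automorphisms fix the tilt of the completion of
$F(\pi^{1/p^\infty})$. They therefore preserve $C^\flat$ and define
elements of $G_F$. The group $\Gamma$ maps onto tame inertia, and
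$\gamma\mapsto\gamma(s)$ is the tame character $\chi_s$ attached to
$\pi^s$; thus $\chi_{1/(q^2-1)}=\omega_2$. The element $g_0$ is an
arithmetic Frobenius which fixes a $(q-1)$-th root of $\pi$. As
$\omega$ is the character attached to $(-\pi)^{1/(q-1)}$, we have
$\omega(g_0)=-1$.

\begin{lemm}\label{hahn}
Let $x\in V_{k,a}$ be an eigenvector of $g_0$, with eigenvalue
$\xi\in\OO_L^\times$. There is a non-zero family $(c_s)_{s\in\QQ}$ in
the completion $\breve L$ of $L^{\mathrm{nr}}$, with $c_s=0$ for
$s\leq0$, such that:
\begin{enumerate}
\item for $r>0$ and $M\in\RR$, the set $\{s:v(c_s)+rs\leq M\}$ is
bounded and well-ordered, and it is empty for $M\ll0$;
\item $\pi^hc_{q^2s}-a\xi c_{qs}+\xi^2c_s=0$;
\item $\sum_{t\in s+\ZZ}\pi^{t-s}Q(t)c_t=0$ for every $s$ and every
polynomial $Q$ of degree $<h$;
\item if $c_s\neq0$, then $\chi_s$ occurs in the restriction of $\Vbar$
to inertia; if moreover $x$ is an eigenvector of $\Gamma$, then its
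character lifts $\chi_s$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider the series $\sum_{s\geq0}c_su^s$ over $\OO_{\breve F}$ whose
support is well-ordered modulo each power of $\pi$. They form a
$\pi$-adically complete flat lift of the perfect ring
$\OO_{\mathbf H}$, which is therefore $W_{\OO_F}(\OO_{\mathbf H})$. A
non-zero Teichm\"uller representative is a power of $u$ times a unit,
so $v_r=\inf(v(c_s)+rs)$ on this ring. Hence $\mathbf B^+\otimes_FL$
embeds in the ring of series over $\breve F\otimes_FL$ which satisfy
(1). Here $g_0$ acts by Frobenius on the coefficients, and $\phi$ is
$g_0$ followed by $u\mapsto u^q$.

Project the expansion of $x$ to a factor $\breve L$ of
$\breve F\otimes_FL$ where it is non-zero. The equation satisfied by
$x$ gives (2), and (2) gives $c_0=0$. The linear forms in (3) vanish on
the multiples of $(u-\pi)^h$. Finally, the coefficient of $u^s$ is a
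linear map on $V_{k,a}$ which transforms under $\Gamma$ by the
Teichm\"uller lift of $\chi_s$, whence (4).
\end{proof}

\section{Computing the reduction: a criterion}

In this section, $F$ and $p$ are arbitrary.

\subsection{Potentials}\label{potentials}

Let $\sigma\in\QQ$ satisfy $h/(q+1)\leq\sigma<h/(q-1)$, and put
\[
A=\frac12\Bigl(\frac h{q-1}-\sigma\Bigr),\qquad B=A+\sigma,\qquad
n=qA-A,\qquad m=B-qA=\sigma-n.
\]
We assume that $n$ or $m$ is an integer. The intervals $I_A=[A,qA)$ and
$I_B=[B,qB)$ are disjoint and have lengths $n$ and $h-n$. Their union
meets every class modulo $\ZZ$ in exactly $h$ points. Let $N_l(s)$ be
the number of points of $I_A\cup I_B$ in $s+p^l\ZZ$.

A \emph{potential} for $\sigma$ is a function
$U(s)=s+\sum_{l\geq0}\psi_l(s)$ on $\QQ$, where $\psi_l$ is bounded,
has period $p^l$ and vanishes for $l\gg0$, such that:
\begin{itemize}
\item[(P1)] $e(N_l-1)\leq\psi_l\leq eN_l$ for $l\geq1$;
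\item[(P2)] the function $G(s)=U(qs)-U(s)$ satisfies $G(A)+G(B)=h$, and
there is $\eps>0$ such that $(G(s)-G(R))/(s-R)\geq\eps$ for
$R\in\{A,B\}$ and $s\neq R$.
\end{itemize}
The \emph{slope} of $U$ is $G(A)$. It is less than $h/2$.

For $s\in I_A\cup I_B$, let $\Lambda_s$ be the polynomial of degree
$h-1$ which takes the value $1$ at $s$ and vanishes at the other points
of $(I_A\cup I_B)\cap(s+\ZZ)$.

\begin{lemm}\label{lagrange}
If $t\in s+\ZZ$, then $v(\pi^{t-s}\Lambda_s(t))\geq U(t)-U(s)$.
\end{lemm}

\begin{proof}
We may assume that $t\notin I_A\cup I_B$. Counting the factors
divisible by $p^l$ in Lagrange's formula gives
$v(\Lambda_s(t))=e\sum_{l>v_p(t-s)}(N_l(t)-N_l(s)+1)$. Now apply (P1)
for $l>v_p(t-s)$, and periodicity for the other $l$.
\end{proof}

\subsection{The maximum principle}

\begin{prop}\label{criterion}
Suppose that $\sigma$ has a potential of slope $v(a)$, and put
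$d=\fl\sigma$.
\begin{enumerate}
\item If $n\notin\ZZ$, then $\Vbar=\ind(\omega_2^{h-(q-1)m})$, which is
irreducible.
\item If $n\in\ZZ$ and $\sigma\notin\ZZ$, then the conclusion of part
\textup{(2)} of the theorem holds.
\item If $\sigma\in\ZZ$, then the conclusion of part \textup{(3)} of
the theorem holds.
\end{enumerate}
\end{prop}

\begin{proof}
The roots $\alpha_A,\alpha_B$ of $X^2-aX+\pi^h$ have valuations
$G(A)<G(B)$, and $a/\alpha_A\equiv1$ modulo $\MM_L$. Take $x$, $\xi$
and $(c_s)$ as in Lemma \ref{hahn}. Write $c_s=c_s^A+c_s^B$, with
$c_s^A=(\xi c_{s/q}-\alpha_Bc_s)/(\alpha_A-\alpha_B)$. For
$R\in\{A,B\}$, the family $c^R$ satisfies Lemma \ref{hahn}(1), and
$\alpha_Rc^R_{qs}=\xi c_s^R$. Put $\|R,s\|=v(c_s^R)+U(s)$, so that
\[ \|R,qs\|=\|R,s\|+G(s)-G(R). \]
For $t>0$, let $t^*$ be the point of $q^{\ZZ}t$ in $I_R$. By (P2),
\begin{equation}\label{orbit}
\|R,t\|\geq\|R,t^*\|+(\eps/q)\,\mathrm{dist}(t,I_R).
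\end{equation}
In particular the infimum $M$ of all the $\|R,s\|$ is finite. For
$s\in I_R$, Lemma \ref{hahn}(3) applied to $\Lambda_s$ reads
\begin{equation}\label{interp}
c_s^R=-\sum_{R'\in\{A,B\}}\ \sum_{t\in s+\ZZ,\ t\notin I_{R'}}
\pi^{t-s}\Lambda_s(t)\,c_t^{R'}.
\end{equation}
By Lemma \ref{lagrange}, some pair $(R',t)$ in this sum satisfies
$\|R',t\|\leq\|R,s\|$.

We claim that $M=\min(\|A,A\|,\|B,B\|)$. Let $\eta>0$ be small. Using
\eqref{orbit} and \eqref{interp} alternately, we find an infinite
sequence $(R_i,t_i)$ with $t_i\notin I_{R_i}$,
$t_{i+1}\equiv t_i^*\bmod\ZZ$ and $\|R_i,t_i\|<M+\eta$. By
\eqref{orbit}, there is $\delta_i$ with $|\delta_i|\leq q\eta/\eps$
such that one of the following holds:
\begin{gather*}
\delta_i<0,\qquad t_i=R_i+\delta_i,\qquad t_i^*=qR_i+q\delta_i;\\
\delta_i\geq0,\qquad t_i=qR_i+\delta_i,\qquad t_i^*=R_i+\delta_i/q.
\end{gather*}
Any two of $A,qA,B,qB$ are either congruent modulo $\ZZ$ or at a
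positive distance in $\RR/\ZZ$. For $\eta$ small, we therefore have
$\delta_{i+1}=q\delta_i$ in the first case and
$\delta_{i+1}=\delta_i/q$ in the second. If $\delta_0<0$, the
$\delta_i$ are unbounded, which is impossible. If $\delta_0>0$, then
$v(c^R_{t_i})$ is bounded along a strictly decreasing sequence of
exponents for some $R$, contrary to Lemma \ref{hahn}(1). Hence
$\delta_0=0$ and $\|R_0,R_0\|=\|R_0,qR_0\|<M+\eta$. This proves the
claim.

It follows that $\chi_A$ or $\chi_B$ occurs in $\Vbar$. Since
$\chi_A\chi_B=\omega^h$, the restriction of $\Vbar$ to inertia is
$\chi_A\oplus\chi_B$. We have $(q^2-1)A=h-(q-1)m$, and
$\chi_A^q\neq\chi_A$ if $n\notin\ZZ$. This proves (1).

Suppose now that $n\in\ZZ$, so that $\chi_A=\omega^n$ and
$\chi_B=\omega^{h-n}$. Consider \eqref{interp} for $s=R$. By
\eqref{orbit}, the pairs other than $(A,qA)$ and $(B,qB)$ have
$\|R',t\|$ larger than $M$ by a fixed amount. Hence, up to terms of
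weighted valuation $>M$, the vector $(c_A^A,c_B^B)$ is fixed by
$\xi\Psi$, where
\[ \Psi_{R,R'}=-\pi^{qR'-R}\Lambda_R(qR')/\alpha_{R'} \]
if $qR'\equiv R\bmod\ZZ$, and $\Psi_{R,R'}=0$ otherwise. By Lemma
\ref{lagrange}, $\Psi$ is integral for the weighted valuation.

In case (2) the matrix $\Psi$ is diagonal and $\chi_A\neq\chi_B$. The
two eigenlines of $\Gamma$ are stable under $g_0$, and we take $x$ in
the one which lifts $\chi_A$. Then $c_B^B=0$, so that
$\xi\Psi_{A,A}\equiv1$. The interpolation points in the class of $A$
are the $A+i$ with $0\leq i<n$ or $d<i\leq d+h-n$. This gives
\[ -\Lambda_A(qA)=(-1)^n\binom dn\Big/\binom{d+h-n}n. \]
Thus $\xi\equiv(-1)^n\lambda(d,n)$. Since $\omega(g_0)=-1$, the
character $\omega^n\mu_{\lambda^{-1}}$ occurs in $\Vbar$, and the
determinant gives the other one.

In case (3) we have $h=2n+(q-1)d$. So $\Vbar\otimes\omega^{-n}$ is
unramified with trivial determinant, and $(-1)^h\equiv1$. The
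interpolation points are the $A+i$ with $0\leq i<n$ or $d\leq i<d+h-n$,
and we find
\[ \Psi_{A,A}\equiv(-1)^n/\lambda(d-1,n),\qquad
\Psi_{B,B}\equiv(-1)^{h-n}\lambda(d,n). \]
By Cramer's rule, $\det\Psi$ is the factor by which the Vandermonde
determinant of these points changes when $A$ and $B$ are replaced by
$qA$ and $qB$. The new set is the old one translated by $1$, so this
factor is $(-1)^{n-1}(-1)^{h-n-1}\equiv1$. The congruence
$\det(1-\xi\Psi)\equiv0$ now gives (3).
\end{proof}

For large slopes the same argument needs no potential.

\begin{prop}\label{large}
Suppose that $v(a)>h/(q+1)$. If $q+1\nmid h$, then
$\Vbar=\ind(\omega_2^h)$. If $h=(q+1)n$, then
$\Vbar=\omega^n\mu_\lambda\oplus\omega^n\mu_{\lambda^{-1}}$ with
$\lambda+\lambda^{-1}=0$.
\end{prop}

\begin{proof}
Take $\sigma=h/(q+1)$, so that $I=I_A\cup I_B=[A,q^2A)$ and $q^2A=A+h$.
Put $\|s\|=v(c_s)+s$ and $\delta=v(a)-\sigma>0$. Lemma \ref{hahn}(2)
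gives
\begin{align*}
\|q^2s\|&\geq\min\bigl(\|s\|+(q^2-1)(s-A),\ \|qs\|+\delta\bigr)
&&\text{if }s\geq A,\\
\|s\|&\geq\min\bigl(\|q^2s\|+(q^2-1)(A-s),\ \|qs\|+\delta\bigr)
&&\text{if }s<A.
\end{align*}
So $M=\inf\|s\|$ is finite. Moreover, if $t\notin I$ and $\|t\|$ is
close to $M$, then $t$ is close to an end of $I$ and $\|t\|\geq\|t^*\|$
with $t^*=q^{\pm2}t\in I$. The interpolation points are consecutive, so
the $\Lambda_s(t)$ are integers. The preceding argument, with $q^2$ in
place of $q$, shows that $\|A\|=M$. Hence $\chi_A=\omega_2^h$ occurs in
$\Vbar$. Up to terms of larger valuation, we have
$c_A\equiv(-1)^h\pi^hc_{A+h}\equiv(-1)^{h+1}\xi^2c_A$. If $q+1\mid h$,
this gives $\xi^2\equiv-1$.
\end{proof}

\subsection{Construction of potentials}\label{walls}

We now reduce the existence of a potential to finitely many
inequalities. It is useful to let the ends of the two intervals vary
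freely. For $(x,y)\in\RR^2$, put $n=(h+x-y)/2$ and $m=(x+y-h)/2$. Take
two \emph{left ends} $A$ and $B=A+x$, and two \emph{right ends}
$A'=A+n$ and $B'=A'+y$. For $P=p^l$, put
\[ N_l(s)=\fl{(s-A)/P}+\fl{(s-B)/P}-\fl{(s-A')/P}-\fl{(s-B')/P}. \]
The situation of \S\ref{potentials} is the case
$(x,y)=(\sigma,q\sigma)$.

The \emph{$l$-walls} are the lines on which one of $n$, $h-n$, $m$,
$m+h$ is a given multiple of $P$. They have direction $(1,1)$ or
$(-1,1)$, and on them a left end is congruent to a right end modulo
$P$. The \emph{order} of a $0$-wall is the largest $l\leq\infty$ for
which it is an $l$-wall. The \emph{$l$-mirrors} are the lines on which
$x$ or $y$ is a given multiple of $P$. Reflection in an $l$-mirror
exchanges the two left ends, or the two right ends, modulo $P$. It
therefore permutes the $l$-walls.

Let $l\geq1$. The four ends cut $\RR/P\ZZ$ into arcs, on each of which
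$N_l$ is constant. A \emph{marking} is a real function $b$ on the
classes of the ends such that $b(A)+b(B)=b(A')+b(B')$ and such that, at
both ends of every arc, $e(N_l-1)\leq b\leq eN_l$ for the value of
$N_l$ on that arc. Let $\Delta_l(x,y)$ be the set of the vectors
$(b(B)-b(A),\,b(B')-b(A'))$, where $b$ runs through the markings.

\begin{lemm}\label{marking}
\begin{enumerate}
\item If a marking increases along an arc, then both ends of the arc
are left ends. If it decreases, both are right ends. We have
$\Delta_l\subset[-e,e]^2$.
\item Off the $l$-walls and $l$-mirrors, $\Delta_l$ consists of one
vector $E_l=(X,Y)$, where
\begin{align*}
X/e&=\fl{(h-n)/P}-\fl{n/P}-\fl{m/P}-\fl{(m+h)/P}+2\fl{x/P},\\
Y/e&=\fl{(h-n)/P}-\fl{n/P}+\fl{m/P}+\fl{(m+h)/P}-2\fl{y/P}.
\end{align*}
The vector field $E_l$ is invariant under reflection in the
$l$-mirrors.
\item On an $l$-wall, $0\in\Delta_l$. If the point is on no $l$-mirror,
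then $\Delta_l$ is the segment from the value of $E_l$ below the wall
to its value above. This segment is parallel to the wall, and $Y$
increases along it.
\end{enumerate}
\end{lemm}

\begin{proof}
If the initial point of an arc is not a left end, then $N_l$ is larger
on the previous arc, so $b$ takes there the largest value allowed by
the arc. If the final point is not a left end, then $b$ takes there the
smallest allowed value. In neither case can $b$ increase, and the
decreasing case is symmetric. Thus $b$ increases along at most one arc,
and by at most $e$. This proves (1).

If the four ends are distinct modulo $P$, the values of $b/e$ are
forced. At $A$, $B$, $A'$ and $B'$ they are respectively
\begin{gather*}
\fl{n/P}+\fl{(m+h)/P}-\fl{x/P},\qquad
\fl{(h-n)/P}+\fl{x/P}-\fl{m/P},\\
\fl{n/P}+\fl{y/P}-\fl{m/P},\qquad
\fl{(h-n)/P}+\fl{(m+h)/P}-\fl{y/P}.
\end{gather*}
This gives (2). On a wall, $N_l$ takes at most two consecutive values,
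so there is a constant marking. Off the mirrors, each coincidence of a
left end with a right end leaves one value of $b$ free between its
values on the two sides of the wall, and the other values are forced.
The formulas then give (3).
\end{proof}

A \emph{state} is a sequence $(X_l,Y_l)_{l\geq0}$ in $\RR^2$ with
almost all terms zero. We put
\[
Z_i=\sum_{0\leq l\leq i}Y_l-\sum_{0\leq l\leq i-f}X_l,\qquad
z_i=\begin{cases}Z_i&\text{if }i<f,\\
qZ_i/(q-1)&\text{if }i\geq f,\end{cases}
\]
and we call $\nu=(h-Z_\infty)/2$ the \emph{slope} of the state. Let
$\sigma$ be as in \S\ref{potentials}. The state is \emph{adapted to}
$\sigma$ if the following conditions hold:
\begin{itemize}
\item $(X_0,Y_0)$ lies on every $0$-wall through $(\sigma,q\sigma)$;
\item $(X_l,Y_l)\in\Delta_l(\sigma,q\sigma)$ for $l\geq1$;
\item for each $i\geq0$, the numbers $z_i$ and $q\sigma$ are either
equal to the same multiple of $p^i$, or strictly between the same two
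consecutive multiples of $p^i$.
\end{itemize}

\begin{prop}\label{construct}
If a state of slope $\nu$ is adapted to $\sigma$, then $\sigma$ has a
potential of slope $\nu$.
\end{prop}

\begin{proof}
For $l\geq1$, choose a marking $b_l$ giving $(X_l,Y_l)$. We may assume
that $b_l=0$ for $l>i_0-f$, for some $i_0\geq f$. There is a function
$b_0$ on $\{A,B\}+\ZZ$ such that $b_0(s+1)=b_0(s)+1$,
$b_0(B)-b_0(A)=X_0$ and $b_0(qB)-b_0(qA)=Y_0$. Put
\[ H_i(s)=\sum_{l\leq i}b_l(qs)-\sum_{l\leq i-f}b_l(s)
\quad\text{for }s\in\Sigma_i=\{A,B\}+p^{i-f}\ZZ. \]
Then $H_i(B)-H_i(A)=Z_i$ and $H_{i_0}(A)+H_{i_0}(B)=h$. The condition
on $z_i$ says that $H_i$ is strictly increasing on $\Sigma_i$. We
replace $b_0(s)$ by $b_0(s)-\eps s$, where $\eps>0$ is small enough for
this to remain true for all $i\leq i_0$.

We extend each $b_l$ to $\QQ$. On an arc $(s',s'')$ we put
\[ b_l(s)=(1-\theta_l(s))\,b_l(s')+\theta_l(s)\,b_l(s''), \]
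where $\theta_l$ has period $p^l$ and values in $[0,1]$. We want to
choose the $\theta_l$ so that, for $i\leq i_0$:
\begin{itemize}
\item[$(*_i)$] on each interval $I$ between consecutive points of
$\Sigma_i$, the function $H_i$ lies between its values at the ends of
$I$.
\end{itemize}
Property $(*_0)$ is automatic. For $i\geq1$, the function $H_i(s)$ is
the sum of $H_{i-1}(s)$, of $b_i(qs)$ and, if $i\geq f$, of
$-b_{i-f}(s)$. Call a summand \emph{bad} on $I=(s',s'')$ if it is
smaller at $s''$ than at $s'$. The first summand is never bad. By Lemma
\ref{marking}(1), the second is bad exactly when $qI$ is an arc along
which $b_i$ decreases. The third is bad exactly when $I$ is an arc
along which $b_{i-f}$ increases, which is always the case if $i=f$. If
one of these two is not bad, it lies between its end values on $I$.
Every arc along which some $b_l$ is not constant arises in this way
from exactly one pair $(i,I)$.

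Suppose that some summand is bad on $I$, and let $g$ be the sum of
those which are not bad. Then $g(s'')>g(s')$. We require the parameter
$\theta_i(qs)$ or $\theta_{i-f}(s)$ of each bad summand to be
\[ \frac{g(s)-g(s')}{g(s'')-g(s')},\quad\text{truncated to }[0,1]. \]
These conditions are compatible with the periods. They ask for a fixed
point of a continuous self-map of a product of copies of $[0,1]$, which
exists by the Schauder--Tychonoff theorem. If $(*_{i-1})$ holds, then
the truncation has no effect, and $H_i$ is an affine function of $g$ on
$I$. So $(*_i)$ follows by induction.

Now put $U(s)=\eps s+\sum_lb_l(s)$. Condition (P1) holds by the
definition of a marking. Since $G(s)=H_{i_0}(s)+\eps(q-1)s$, condition
(P2) follows from $(*_{i_0})$, and $G(A)=\nu$.
\end{proof}

\section{Computing the reduction: the case $2e<p$}

We now assume that $2e<p$ and $h\geq q+1$. We construct a path of
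states, and remove the intervals on which one of the inequalities for
the $z_i$ fails. A reflection shows that the slope is the same at both
ends of a removed interval, so that no slope is lost. Besides the fact
that $p$ is odd, we use the hypothesis through the inequalities
\begin{equation}\label{small}
2ei\leq p^i-1\quad(i\geq1),\qquad
2e(2i-f)\leq(q-1)p^{\max(i-2f+1,\,0)}\quad(i\geq f).
\end{equation}
The first is strict for $i\geq2$. The second follows from
$3f-2\leq1+p+\dots+p^{f-1}$ if $i\leq2f-1$, and then by induction on
$i$.

\subsection{A path of states}

For $j_0\leq j\leq j_1$, let $C_j$ be the diagonal of the square
$[d_j,d_j+1]\times[j,j+1]$ which lies on a $0$-wall, oriented upwards.
Its direction is $(1,1)$ if $j$ is flat and $(-1,1)$ if $j$ is steep.
It meets the line $y=qx$ at a point $(\sigma_j,q\sigma_j)$, which is
interior to $C_j$ unless $j$ is flat and $j\equiv0,-1\bmod q$. Along
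$C_j$ we have $n=d_j-m_j$ if $j$ is flat, and $m=\lceil m_j\rceil$ if
$j$ is steep.

Let $E_l'(j)$ and $E_l''(j)$ be the values of $E_l$ in the square,
below and above $C_j$. A state \emph{belongs to} $j$ if
$(X_0,Y_0)\in C_j$ and $(X_l,Y_l)\in[E'_l(j),E''_l(j)]$ for all
$l\geq1$.

The \emph{station} of $j$ is the end of $C_j$ with abscissa $d_j$ if
$j-qd_j<(q-1)/2$, the end with abscissa $d_j+1$ if $j-qd_j>(q-1)/2$,
and the midpoint in the remaining case. A station whose ordinate is at
distance at most $1/2$ from $q/2+q\ZZ$ serves only one index $j$, and
its \emph{order} is that of the wall containing $C_j$. Every other
station is \emph{double}: it serves two consecutive indices, and its
order is the larger of the orders of the two walls through it.

The path is parametrized by a time $\tau$. The point $(X_0,Y_0)$ runs
along $C_{j_0},\dots,C_{j_1}$, with $w=Y_0$ increasing at unit speed.
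On $C_j$, the vector $(X_l,Y_l)$ is $E_l'(j)$ before the station and
$E_l''(j)$ after it. At a station of order $K$, the point $(X_0,Y_0)$
pauses, and the other vectors change as follows.
\begin{itemize}
\item For $l=1,\dots,K$ in turn, $(X_l,Y_l)$ goes linearly to $0$ in
unit time.
\item At the next instant, the \emph{centre} of the pause, the vectors
with $l>K$ take their new values.
\item For $l=K,\dots,1$ in turn, $(X_l,Y_l)$ goes linearly from $0$ to
its new value in unit time.
\end{itemize}
The stations of $j_0$ and $j_1$ lie on the walls $m=0$ and $n=0$, of
infinite order. For them we take $K$ to be a very large integer. The
path begins at the centre of the first and ends at the centre of the
second.

A \emph{move of order $l\geq0$} is an interval of time during which
$(X_l,Y_l)$ varies linearly and is not constant. A state of the path is
\emph{$i$-neutral} if $(X_0,Y_0)$ is a station and $(X_l,Y_l)=0$ for
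$1\leq l\leq i$.

Let $J\in p\ZZ$. If $j_0<J\leq j_1$, let $\tau_J$ be the time at which
$w=J$, taking the centre of the pause if there is a station of ordinate
$J$. Let $K_J$ be the order of that station, or $0$ if there is none.
Put $\tau_J=-\infty$ if $J\leq j_0$ and $\tau_J=+\infty$ if $J>j_1$.

\begin{lemm}\label{path}
\begin{enumerate}
\item Every move belongs to an index $j$ and has the direction of
$C_j$, except for some \emph{hidden} moves of direction $(-1,1)$. These
occur between flat indices $J-1$ and $J$ with $q\mid J$, at a station
of order greater than $v_p(J)$.
\item The path is discontinuous exactly at the finite $\tau_J$ with
$K_J<i=v_p(J)$. Only the $Y_l$ with $l\leq i$ and the $X_l$ with
$l\leq i-f$ can jump there, and the slope jumps up. Just after
$\tau_J$, we have $z_i<J$, and $Y_l=-e$ for $K_J<l\leq i$.
\item Before levelling, $s_j^+$ and $s_j^-$ are the slopes when the
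path enters and leaves $j$. The possible exceptions are $s_{j_0}^+$ if
it is infinite, and $s^-_{J-1}$, $s_J^+$ for $J\in p\ZZ\setminus q\ZZ$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), by Lemma \ref{marking}(3) we only have to consider a double
station, serving $j-1$ and $j$. Let $\kappa\leq K$ be the orders of the
two walls through it. The moves of order at most $\kappa$ belong to
$j-1$ before the centre, and to $j$ after it. If $\kappa<K$, the
station is on no $l$-mirror with $l>\kappa$, since the reflection would
exchange the two walls. For these $l$, the old and new values of
$(X_l,Y_l)$ are therefore the values of $E_l$ on the two sides of the
wall of order $K$. So the remaining moves belong to whichever of $j-1$
and $j$ lies on that wall. If $q\mid j$, then $C_{j-1}$ and $C_j$ lie
on the same wall. When its order is $K$, we change index at the centre.
Otherwise the remaining moves are the hidden ones. This fixes the times
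at which the path enters and leaves each index.

For (2), a vector with $l>K_J$ changes at $\tau_J$ only by crossing
mirrors, away from the $l$-walls. By Lemma \ref{marking}(2), $Y_l$ then
jumps from $e$ to $-e$ if $l\leq i$, and $X_l$ jumps from $-e$ to $e$
if $l\leq i-f$. The only other jump is that of $X_0$ from $J/q-1$ to
$J/q+1$, when $q\mid J$ and $J$ is steep.

For (3), Legendre's formula shows that a state with
$(X_l,Y_l)=E_l(x,y)$ for all $l\geq1$ has slope
\[ \frac{h+X_0-Y_0}2+
v\Bigl(\frac{\fl x!\,\fl y!}{\fl m!\,\fl{m+h}!}\Bigr). \]
This is $s_j^+$ for the initial point of $C_j$ with the $E_l'(j)$, and
$s_j^-$ for the final point with the $E_l''(j)$. The slope is constant
on the states of a flat index. For a steep index, the only possible
discrepancy is at a double station, where the vectors with
$1\leq l\leq\kappa$ are $0$ when the index changes. If $p\nmid j$, then
$E_l''(j-1)=E_l'(j)$ for these $l$. This vector is parallel to both
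walls, so it is indeed $0$.
\end{proof}

Along a move of order $l$, every $z_i$ is non-decreasing. It is
strictly increasing if $l\leq i$, unless the direction is $(1,1)$ and
$l\leq i-f$. The slope is constant in the direction $(1,1)$, and
strictly decreasing in the direction $(-1,1)$.

\subsection{Reflections}

For a non-zero $J\in p\ZZ$ with $i=v_p(J)$, consider the condition
\[
(\mathrm C_J)\qquad
z_i\geq J\ \text{ if }\ \tau_J<\tau<\tau_{J+p^i},\qquad
z_i\leq J\ \text{ if }\ \tau_{J-p^i}<\tau<\tau_J.
\]
It holds at every $i$-neutral state. By \eqref{small}, it also holds
whenever
\begin{equation}\label{far}
|w-J|\geq p^i/2,\qquad\text{or}\qquad
i<f\ \text{ and }\ |w-J|\geq(p^i-1)/2.
\end{equation}
Indeed, $|z_i-w|\leq ei$ if $i<f$. If $i\geq f$, then
$|Z_i-(w-X_0)|\leq e(2i-f)$, and $w\geq J+p^i/2$ implies that
$w-X_0\geq(1-1/q)(J+p^i/2)$. The other side is symmetric.

Let $T_i$ be the set of times at which $(\mathrm C_J)$ holds for all
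$J$ with $v_p(J)\leq i$. Thus $T_0$ is the whole path. Let $T$ be the
intersection of the $T_i$.

\begin{lemm}\label{reflect}
Let $j_0<J\leq j_1$ and $i=v_p(J)>K_J$. There is $r_J>0$ such that the
times $\tau_J\pm r_J$ lie in $T_{i-1}$ and satisfy $(\mathrm C_J)$ and
$|w-J|\leq p^i/2$, and such that for $0<r\leq r_J$:
\begin{enumerate}
\item $z_{i'}(\tau_J-r)+z_{i'}(\tau_J+r)=2J$ for $i'\leq i$;
\item $Z_{i'}-Z_i$ takes the same value at $\tau_J\pm r$ for
$i'\geq i$.
\end{enumerate}
\end{lemm}

\begin{proof}
We follow the two points $\tau_J\pm r$ as $r$ increases, and specify
when to stop. We shall check that until then:
\begin{itemize}
\item the two values of $Y_0$ have sum $2J$, and those of $Y_l$ are
opposite for $1\leq l\leq i$;
\item if $i\geq f$, the two values of $X_0$ have sum $2J/q$, and those
of $X_l$ are opposite for $1\leq l\leq i-f$;
\item all other coordinates are equal.
\end{itemize}
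This implies (1) and (2). Since the first and last stations have very
large order, the rules below stop us before either end of the path.

Suppose that $i<f$. Stop as soon as one of the points is about to treat
the order $i+1$ in a pause, or to leave the range of indices
$J-(p^i-1)/2\leq j<J+(p^i-1)/2$. The reflection in $y=J$ preserves the
segments $C_j$ of this range and their stations. It also preserves the
$l$-walls and the fields $E_l$ for $l\leq i$, while the vectors with
$l>i$ do not change. This gives the symmetry. When we stop, either the
states are $i$-neutral, or $|w-J|=(p^i-1)/2$ and \eqref{far} gives all
the required conditions.

Suppose that $i\geq f$, and put $D=J/q$ and $N=\max(i-f+1,f)$. Call a
station \emph{near} if $|w-J|<(q-1)/2$ and \emph{distant} otherwise.
Stop as soon as one of the following happens:
\begin{enumerate}
\item[(i)] one of the points is about to treat the order $i+1$;
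\item[(ii)] one of them is about to treat the order $i-f+1$ at a
distant station;
\item[(iii)] $|w-J|=p^N/2$.
\end{enumerate}
The symmetry of centre $(D,J)$ preserves the segments $C_j$ and the
stations, as well as the $l$-walls and $E_l$ for $l\leq i-f$. The near
stations are double and lie on the line $x=D$, so they are also
exchanged by the reflection in $y=J$. For $i-f<l\leq i$, this
reflection preserves the $l$-walls and $E_l$, and the line $x=D$ is not
an $l$-mirror. So the values of $(X_l,Y_l)$ before and after a near
station are those of $E_l$ on that line. Beyond the near stations, the
vectors with $l>i-f$ do not change before we stop, as no $l$-mirror is
crossed. Those with $l>i$ do not change at all. This gives the
symmetry.

It remains to check the conditions when we stop. In case (i) the states
are $i$-neutral. In case (ii) they are $(i-f)$-neutral, and on the
right we have
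\[ Z_i-(q-1)D\geq(q-1)/2-ef\geq0. \]
The conditions $(\mathrm C_{J'})$ with $i-f<v_p(J')<i$ then follow from
\eqref{far}, because $|w-J|\leq p^{i-f+1}/2$ if $N=i-f+1$, and
$|w-J|\in\{(q-1)/2,q/2\}$ if $N=f$. In case (iii), \eqref{far} applies
to every $J'$ with $v_p(J')<i$, and \eqref{small} gives
\[ Z_i-(q-1)D\geq(q-1)p^{N-f}/2-e(2i-f)\geq0. \qedhere \]
\end{proof}

\begin{prop}\label{gaps}
The set $T_i$ is obtained from $T_{i-1}$ by removing an interval
$|\tau-\tau_J|<\rho_J$, with $0<\rho_J\leq r_J$, for each $J$ as in
Lemma \ref{reflect}. The slope, and the $z_{i'}$ with $i'\geq i$, take
the same value at both ends of such an interval.
\end{prop}

We call these intervals the \emph{gaps of step $i$}, and we count
$\tau_J$ as part of its gap. The proposition allows us to extend $\nu$
and the $z_{i'}$, $i'\geq i$, from $T_i$ to the whole path by constants
across the gaps. The extensions are continuous and monotone between
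consecutive times $\tau_J$ with $p^{i+1}\mid J$. We write $\nu_i$ for
the extension of $\nu$.

\begin{proof}
We use induction on $i$. Let $v_p(J)=i$. The extension of $z_i$ from
$T_{i-1}$ is continuous and non-decreasing on the two intervals which
occur in $(\mathrm C_J)$. If $K_J\geq i$, or if $\tau_J$ is infinite,
then $(\mathrm C_J)$ holds on $T_{i-1}$ by comparison with an
$i$-neutral state: the one at $\tau_J$, or an end of the path.

Otherwise $z_i<J$ just after $\tau_J$, and $z_i\geq J$ at $\tau_J+r_J$.
Let $\tau_J+\rho_J$ be the first time at which the extension equals
$J$. It lies in $T_{i-1}$. By Lemma \ref{reflect}(1), the set $T_{i-1}$
is symmetric about $\tau_J$ up to distance $r_J$, and $(\mathrm C_J)$
fails on it exactly for $|\tau-\tau_J|<\rho_J$. At both ends we have
$z_i=J$, and Lemma \ref{reflect}(2) gives the last assertion.
\end{proof}

\subsection{The levelled sequence}

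\begin{prop}\label{levelling}
After step $i$ of the levelling, $s_j^+$ and $s_j^-$ are the values of
$\nu_i$ when the path enters and leaves $j$. The possible exceptions
are $s^+_{j_0}$ if it is infinite, and $s^-_{J-1}$, $s_J^+$ for
$i<v_p(J)<f$. Moreover:
\begin{enumerate}
\item the final sequence is non-increasing, and its finite terms lie in
$\frac12\ZZ$;
\item the exceptional slopes are the slopes at the ends of the gaps of
steps $i\geq f$, and they lie in $\frac12\ZZ$;
\item an index $j_0<j<j_1$ is not discarded if and only if it has a
move in $T_{f-1}$;
\item among the non-discarded $j$ with a given $d_j$, flat and steep
indices alternate.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction, starting from Lemma \ref{path}(3). We prove (3),
with $T_i$ in place of $T_{f-1}$, and (4) after each step $i<f$. Let
$v_p(J)=i$. If there is a gap at $J$, let $\Theta'$ be the slope at its
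ends.

\emph{The case $i<f$.} Suppose that $K_J\geq i$. Then $\nu$ is
continuous at $\tau_J$, and the moves of order $0$ with $|w-J|\leq1/2$
lie in $T_i$ by \eqref{far}. One of $J-1$ and $J$ is steep, so rule (a)
gives $t=1$. It assigns to $s^-_{J-1}$ and $s_J^+$ the slope of the
flat one, as required.

Suppose that $K_J<i$. We claim that the last move of $T_{i-1}$ before
the gap and the first one after it belong to indices $J-t$ and $J+t-1$,
with the same $t$. If they begin at distance less than $r_J$ from
$\tau_J$, this follows from the reflection. If not, then $z_i=J$ at
$\tau_J+r_J$. This state is not $i$-neutral, so $w-J=(p^i-1)/2$, and
\eqref{small} forces $i=1$. Neither point has treated the order $1$,
since $z_1=w\neq J$ at a $1$-neutral state. Hence both points leave
their range of indices at the same moment. The next two indices lie
entirely in $T_1$ by \eqref{far}, which proves the claim.

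One of $J-t$ and $J+t-1$ is flat, with slope $\Theta'$. In the other
one the slope moves strictly away from $\Theta'$. For $1\leq t'<t$ we
have $s^+_{J-t'}\leq\Theta'\leq s^-_{J+t'-1}$. So $t$ and $\Theta'$ are
the numbers given by rule (a). The two indices keep a move in $T_i$,
and those between them do not. This preserves (3) and (4). All finite
terms are still integers.

\emph{The case $i\geq f$.} By Lemma \ref{path}, we have
$s^-_{J-1}<s_J^+$ exactly when $K_J<i$, and we assume this. Put
$\gamma_\pm(r)=\nu_{i-1}(\tau_J\pm r)$. Then $\gamma_+$ is
non-increasing and $\gamma_-$ is non-decreasing. By Lemma
\ref{reflect}, they first meet at $r=\rho_J$, with value $\Theta'$.

Let $r_t^+$ and $r_t^-$ be the values of $r$ at which the two points
leave $J+t-1$ and $J-t$ respectively, with $r_0^\pm=0$. By the
symmetries in the proof of Lemma \ref{reflect}, these values agree
before $r_J$, with one possible exception: at near stations, the points
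may leave two steep indices at different moments. In that case the
point which leaves first stays in a flat index until the other one
leaves, and then both are in flat indices.

Let $t$ be the least integer with $\rho_J\leq\max(r_t^+,r_t^-)$. Since
$\gamma_+$ and $\gamma_-$ are not both constant just before $\rho_J$,
we have $r^+_{t-1}=r^-_{t-1}$. From then on, as long as $r\leq\rho_J$
and $r\leq\min(r_t^+,r_t^-)$, the two slopes vary by opposite amounts.
Their mean is therefore
\[ \Theta''=(s^+_{J-t+1}+s^-_{J+t-2})/2. \]
If $\rho_J\leq\min(r_t^+,r_t^-)$, then $\Theta'=\Theta''$. If
$r_t^-<\rho_J$, then $\Theta'=s^+_{J-t}\leq\Theta''$. If
$r_t^+<\rho_J$, then $\Theta'=s^-_{J+t-1}\geq\Theta''$. In all cases
$s^-_{J+t-1}\leq\Theta'\leq s^+_{J-t}$, while
$s^+_{J-t'}<s^-_{J+t'-1}$ for $1\leq t'<t$. So $t$ and $\Theta'$ are
the numbers given by rule (b).

Finally, $\Theta''\in\frac12\ZZ$. Indeed, its two terms are integers
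unless they come from gaps of steps at least $f$. The ends of these
gaps lie beyond the near stations, where the vectors with $l>i-f$ are
integral, and there
\[ 2\Theta''=h-(q-1)J/q-\sum_{l>i}Y_l+\sum_{l>i-f}X_l. \]
For $i\gg0$, the function $\nu_i$ is continuous and non-increasing on
the whole path. This completes the proof of (1) and (2).
\end{proof}

\subsection{The reduction of $V_{k,a}$}

From now on, $(s_j^\pm)$ is the levelled sequence.

\begin{lemm}\label{valid}
Let $\tau\in T$, $i\geq1$ and $J\in p^i\ZZ$, with
$\tau_J<\tau<\tau_{J+p^i}$. Then $z_i\geq J$. If $i\geq f$ and $z_i=J$,
then either the slope is exceptional, or $J$ is flat and $w\leq J+1$.
The symmetric statements hold for $\tau_{J-p^i}<\tau<\tau_J$.
\end{lemm}

\begin{proof}
Suppose first that there is an $i$-neutral state at a time
$\tau'\in[\tau_J,\tau]$. This is always the case if $J\leq j_0$. By
monotonicity on $T_i$, we have $z_i(\tau)\geq z_i(\tau')\geq J$. If
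$i\geq f$ and equality holds, then the station at $\tau'$ is $(J/q,J)$,
so $J$ is flat and $J+1$ is steep. The move with $J+1<w<J+3/2$ lies in
$T_i$ by \eqref{far}, and it increases $z_i$. Hence $w\leq J+1$.

Suppose that there is no such state. Then there is no move of order
greater than $i$ between $\tau_J$ and $\tau$. We use descending
induction on $i\leq v_p(J)$. If $i=v_p(J)$, the inequality is
$(\mathrm C_J)$. In case of equality, the slope at $\tau$ is the slope
at $\tau_J+\rho_J$, which is exceptional if $i\geq f$. If $i<v_p(J)$,
then $Y_{i+1}=-e$ by Lemma \ref{path}(2). Since $X_0\geq J/q$ and
$X_l\geq-e$ for $l\geq1$, the inequality $z_{i+1}\geq J$ implies
$z_i\geq J$, and strictness is preserved.
\end{proof}

\begin{coro}\label{final1}
Assertions \textup{(1)}, \textup{(2)} and \textup{(3)} of the theorem
hold.
\end{coro}

\begin{proof}
Let $j$ be as in (1) or (2), so that $(\sigma_j,q\sigma_j)$ is interior
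to $C_j$. Consider the states belonging to $j$ such that
\begin{equation}\label{weak}
p^i\fl{j/p^i}\leq z_i\leq p^i\fl{j/p^i}+p^i\quad\text{for all }i\geq0.
\end{equation}
They form a convex set. By Lemma \ref{valid}, this set contains the
states of $T$ at which the path is in $j$. If all the inequalities
\eqref{weak} are strict, the state is adapted to $\sigma_j$.

Suppose that $j$ has a move in $T$, of order $l$, and take an interior
time of this move with non-exceptional slope. For $i\geq f$, the
inequalities \eqref{weak} are strict by Lemma \ref{valid}. For
$l\leq i<f$, they are strict because $z_i$ increases along the move.
For the other $i$ we have $z_i=w$, and they become strict when we push
$(X_0,Y_0)$ slightly into the interior of $C_j$. So there is a state
adapted to $\sigma_j$.

In case (2), the index $j$ has a move in $T_{f-1}$ by Proposition
\ref{levelling}. This move meets no later gap, because $s_j^+$ is not
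exceptional. All the states of $j$ have the same slope $s_j^+$, and we
conclude by Propositions \ref{construct} and \ref{criterion}.

In case (1) with $j\neq j_0$, the index $j$ has a move in $T$ because
$s_j^-<s_j^+$, and the slope is not constant along it. So the convex
set contains an adapted state, and its slopes cover $[s_j^-,s_j^+]$.
Taking convex combinations, we get an adapted state for every slope in
$(s_j^-,s_j^+)$, and we conclude in the same way. If $j=j_0$, then
$\sigma_j=h/(q+1)$. The state with $(X_0,Y_0)=(\sigma_j,q\sigma_j)$ and
all other vectors zero is adapted, and has slope $h/(q+1)$. Convexity
then covers the slopes up to $h/(q+1)$, and Proposition \ref{large}
covers the larger ones.

In case (3), put $i=v_p(j)$. The station $(d,qd)$ has order at least
$i$, since otherwise $s^-_{j-1}=s_j^+$ would be exceptional. If $j=j_0$
and $v(a)>h/(q+1)$, apply Proposition \ref{large}. In the other cases,
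the final extension of $\nu$ takes the value $v(a)$ during the pause at
this station. It does so at an $i$-neutral state, because the moves of
order at most $i$ in this pause have direction $(1,1)$. This state lies
in $T$, as it is $i$-neutral and $v(a)$ is not exceptional. Its vectors
lie in the sets $\Delta_l(d,qd)$, by Lemma \ref{marking}. We have
$z_{i'}=qd$ for $i'\leq i$, and Lemma \ref{valid} gives the strict
inequalities for $i'>i$. So the state is adapted to $\sigma=d$, and
Propositions \ref{construct} and \ref{criterion} apply.
\end{proof}

\begin{coro}\label{final2}
Every $a\in\MM_L$ whose valuation is not exceptional falls under one of
the three cases of the theorem.
\end{coro}

\begin{proof}
The levelled sequence goes from $+\infty$ to $0$. It decreases strictly
only within a steep index, or between flat indices $J-1$ and $J$ with
$q\mid J$. Suppose that $v(a)$ is covered by neither (1) nor (3). The
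terms equal to $v(a)$ then run from $s_j^-$ to $s_{j'}^+$, where $j<j'$
are steep and not discarded. There is no multiple of $q$ in $(j,j']$,
since by rule (b) the slope $v(a)$ would then be exceptional or covered
by (3). By Proposition \ref{levelling}(4), there is a non-discarded
flat index between $j$ and $j'$, and (2) applies to it.
\end{proof}

\end{document}
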